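\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sobolev Inequalities and Uniform Rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

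\begin{abstract}
We prove that if a measure in $\R^n$ grows at most like $r^d$ and satisfies a $d$-dimensional Sobolev inequality, then $d$ is an integer and the support is uniformly rectifiable. No Poincar\'e inequality is assumed. Without the growth condition, the support is still countably rectifiable. Both results come from a sharp criterion for uniform rectifiability in terms of the capacities of annuli.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d>0$ and $1\le p<\infty$. We say a Radon measure $\mu$ on $\R^n$ satisfies a \emph{$d$-dimensional Sobolev inequality}, with constants $S>0$ and $m\in(0,\infty]$, if
\begin{equation}\label{e:sobolev}
\|u\|_{L^p(\mu)}\le S\,\mu(\supp u)^{1/d}\,\|\nabla u\|_{L^p(\mu)}
\end{equation}
for all $u\in C^1_c(\R^n)$ with $\mu(\supp u)<m$. This is the Faber--Krahn form of the inequality, and the more familiar forms imply it. If $p<d$, H\"older's inequality derives it, with $m=\infty$, from
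\[
\|u\|_{L^{dp/(d-p)}(\mu)}\le S\|\nabla u\|_{L^p(\mu)},
\]
and with $m<\infty$ from the version that has an extra term $\|u\|_{L^p(\mu)}$ on the right. For $p=1$ it is an isoperimetric inequality. For $p=2$ it follows from Nash's inequality, and so from an upper bound $Ct^{-d/2}$ for the heat kernel. See \cite{BCLS95} for the relations between these forms.

The condition holds for stationary $d$-varifolds of density at least one, by the work of Allard \cite{All72} and of Michael and Simon \cite{MS73}. It also holds, for a suitable exponent, on Ahlfors regular sets that support a Poincar\'e inequality. It is, however, far weaker than a Poincar\'e inequality. It passes to sums of measures, so it holds on two parallel planes, and in general it gives no way to join two prescribed points by a curve.

A Radon measure $\mu$ with support $X$ is \emph{Ahlfors $d$-regular}, with constant $A\ge1$, if $\diam X>0$ and
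\[
A^{-1}r^d\le\mu(B(x,r))\le Ar^d\qquad\text{for }x\in X,\ 0<r<\diam X.
\]
In that case we call $X$ Ahlfors $d$-regular too. Following David and Semmes \cite{DS91}, when $d$ is an integer such a set is \emph{uniformly rectifiable} (UR) if there are $L,c>0$ such that each of these balls contains a subset of $X$ that has $\cH^d$-measure at least $cr^d$ and is $L$-bi-Lipschitz to a subset of $\R^d$. A set is \emph{countably $\cH^d$-rectifiable} if countably many Lipschitz images of $\R^d$ cover it up to an $\cH^d$-null set. Our starting point is the following quantitative counterpart to the rectifiability results in Cheeger's work \cite{Che99}.

\begin{theorem}[Azzam \cite{Azz21}]\label{t:azzam}
If $2\le d<n$ are integers, every Ahlfors $d$-regular set in $\R^n$ with a weak $(1,d)$-Poincar\'e inequality is UR.
\end{theorem}

We show that the Sobolev inequality alone is responsible for this, and that it forces rectifiability for completely arbitrary measures.

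\begin{maintheorem}
Let $\mu$ be a nonzero Radon measure on $\R^n$ satisfying \eqref{e:sobolev} for some $d>0$ and $1\le p<\infty$, and let $X=\supp\mu$.
\begin{enumerate}[\rm(1)]
\item Suppose $\mu(B(x,r))\le\lambda r^d$ for all balls, and $(\diam X)^d\le\lambda m$ (which is no restriction if $m=\infty$). Then $d$ is an integer, $\mu$ is Ahlfors $d$-regular, and $X$ is UR.
\item With no assumption on the growth of $\mu$, the set $X$ is countably $\cH^d$-rectifiable if $d$ is an integer, and $\cH^d(X)=0$ if it is not.
\item Suppose $d\le n$ is an integer and $\lambda,\rho>0$ satisfy $\lambda(1000\rho)^d<m$. Let
\[
G_{\lambda,\rho}=\{x\in X:\mu(B(x,r))\le\lambda r^d\text{ for all }0<r\le1000\rho\}.
\]
Then every subset of $G_{\lambda,\rho}$ of diameter at most $\rho$ is contained in a $d$-dimensional UR set.
\end{enumerate}
The constants in {\rm(1)} and {\rm(3)} depend only on $n,d,p,S$ and $\lambda$.
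\end{maintheorem}

One can read this as a converse to the Michael--Simon inequality. The exponent $p$ has to be finite: the Sierpi\'nski carpet is quasiconvex and Ahlfors regular of non-integer dimension, and so it satisfies \eqref{e:sobolev} with $p=\infty$.

Hyde, Villa and Violo \cite{HVV26} recently proved that every bounded UR set in $\R^n$ lies in an Ahlfors regular set in $\R^{n+1}$, of the same dimension, with a $(1,1)$-Poincar\'e inequality. Combining the two results gives a characterization.

\begin{corollary}\label{c:char}
Let $d$ be an integer. A bounded Ahlfors $d$-regular set $X\subseteq\R^n$ is UR if and only if it lies in the support $Z\subseteq\R^{n+1}$ of an Ahlfors $d$-regular measure satisfying \eqref{e:sobolev} for some $p<\infty$ and some $m\gec(\diam Z)^d$.
\end{corollary}

The Main Theorem rests on a criterion that uses still less. For a compact subset $E$ of an open set $\Omega\subseteq\R^n$, put
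\[
\capa_p(E,\Omega)=\inf\Big\{\int|\nabla u|^p\,d\mu:\ u\in C^1_c(\Omega),\ u\ge1\text{ on }E\Big\}.
\]
This is at least the $p$-modulus of the family of curves in $\supp\mu$ that start in $E$ and leave $\Omega$, so a lower bound on that modulus is enough in what follows.

\begin{theorem}\label{t:cap}
Let $\mu$ be Ahlfors $d$-regular in $\R^n$ with constant $A$ and support $X$. Let $k$ be the smallest integer with $k\ge d$, and let $1\le p<\infty$. There is $K=K(A,d,p)$ with the following property. Suppose that for a single $\ve\in(0,1/100)$,
\begin{equation}\label{e:cap}
\capa_p\big(\overline B(x,\ve r),B(x,r)\big)\ge K\ve^{d-k+1}r^{d-p}
\end{equation}
for all $x\in X$ and $0<r<A^{-1}\diam X$. Then $d=k$ and $X$ is UR, with constants depending only on $n,d,p,A$ and $\ve$.
\end{theorem}

For integer $d$ the threshold is $K\ve r^{d-p}$, and it is sharp up to the value of $K$. Indeed, let $p>d-1\ge1$, let $C$ be the four-corner Cantor set, and let $X=[0,1]^{d-1}\times C$. This set is far from flat in every ball, so it is not UR. But Morrey's inequality on each slice $[0,1]^{d-1}\times\{z\}$, integrated over $z$, shows that the capacity in \eqref{e:cap} is $\gec\ve r^{d-p}$ for every $\ve$.

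The closest earlier work is Theorem \ref{t:azzam}, together with Merlo's recent proof of the WALA conjecture \cite{Mer26}, which says that an Ahlfors regular set is UR if Lipschitz functions on it are nearly affine at most places and scales. Since \eqref{e:sobolev} does not compare the values of a function on different sheets of $X$, it gives no direct access to that hypothesis, and we use neither result. On the qualitative side, Alberti and Marchese \cite{AM16}, De Philippis and Rindler \cite{DPR16}, and Bate and Weigt \cite{BW25} developed the link between families of curves, divergence constraints and rectifiability.

We mention two settings in which the lack of a growth condition in (2) and (3) matters. First, \eqref{e:sobolev} is inherited by push-forwards under proper Lipschitz maps. Hence the Main Theorem applies to proper Lipschitz images in $\R^n$ of any metric measure space with a $d$-dimensional Sobolev inequality. For spaces with a Poincar\'e inequality, compare the work of G.~C.~David and Kinneberg \cite{DK17}. Second, De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR26} have proved the Michael--Simon inequality for anisotropic integrands satisfying their condition (AC1). Applied to $|u|\,\|V\|$, their Theorem 1.1 gives \eqref{e:sobolev}, with $p=1$, for the weight of any stationary rectifiable varifold $V$ in $\R^n$ of density at least one. No monotonicity formula is available for such varifolds, and (3) supplies quantitative rectifiability wherever the density ratios are bounded.

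Here is the idea of the proof. By duality, \eqref{e:cap} produces a divergence-free vector field that carries a unit flux across the annulus. A thin slab around a $(k-1)$-plane has too little mass to carry all of this flux along the plane, so somewhere the field has a nonzero average transversal to the plane. The averages of the field over cubes form a martingale. Wherever the martingale is nearly constant, the vanishing of the divergence says that $\mu$ itself is nearly invariant under translation in the direction of the average. Orthogonality of martingale differences makes this a Carleson estimate. Varying the plane gives $k$ independent directions of invariance, so $X$ is usually close to a union of parallel $k$-planes, and a theorem of David and Semmes finishes the argument. To remove the growth condition, we replace the part of $\mu$ with large density by a network of $d$-dimensional discs.

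Two steps of this plan are taken from \cite{Azz21}: the reduction to one direction transversal to a fixed plane, and the passage from a large subset of each cube to a Carleson estimate. Approximate invariance in $d$ directions is also the intermediate goal in \cite{Mer26}, where it is reached by other means. Square function estimates for divergence-constrained measures appear, in terms of the heat flow, in \cite{DGPR26}.

\section{Preliminaries}

\subsection{Notation}

The symbol $a\lec b$ stands for $a\le Cb$, where the parameters allowed in $C$ are listed at the start of each argument, and $a\sim b$ stands for $a\lec b\lec a$. Balls $B(x,r)$ are open balls in $\R^n$. We denote by $\cG(n,k)$ the set of $k$-dimensional subspaces of $\R^n$, and by $\pi_V$ the orthogonal projection onto $V$. The mean of a function $F$ over a set $Q$ with respect to $\mu$ is $F_Q$.

\subsection{Sobolev and Morrey inequalities}

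The next lemma is the usual truncation argument of De Giorgi and Stampacchia. We include it to make clear that it needs nothing from $\mu$ besides \eqref{e:sobolev}. From now on, whenever \eqref{e:sobolev} is assumed, we set $q=p+d$.

\begin{lemma}\label{l:sup}
Suppose $\mu$ satisfies \eqref{e:sobolev}, and let $X=\supp\mu$. If $u\in C^1_c(\R^n)$ and $\mu(\supp u)<m$, then
\begin{equation}\label{e:sup}
\sup_X|u|\lec\mu(\supp u)^{\frac1d-\frac1q}\|\nabla u\|_{L^q(\mu)}.
\end{equation}
Moreover,
\begin{equation}\label{e:lower}
\mu(B(x,r))\gec\min\{m,r^d\}\qquad\text{for }x\in X,\ r>0.
\end{equation}
The constants depend only on $d,p$ and $S$.
\end{lemma}

\begin{proof}
Write $a=\frac1d-\frac1q>0$, $v=\mu(\supp u)$, $g=\|\nabla u\|_{L^q(\mu)}$ and $f(t)=\mu(\{|u|\ge t\})$. Given $0<s<t$, take a smooth $h$ with $h=0$ on $[0,s]$, $h=t-s$ on $[t,\infty)$ and $|h'|\le2$. Applying \eqref{e:sobolev} to $h(|u|)$, and then H\"older's inequality, we get
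\[
(t-s)f(t)^{1/p}\le2Sg\,f(s)^{\frac1p+a}.
\]
Let $T>2^{2+1/(ap)}Sgv^a$ and $t_j=(2-2^{-j})T$. Induction on $j\ge0$ gives $f(t_j)\le2^{-j/a}v$, so $f(2T)=0$. As $u$ is continuous, \eqref{e:sup} follows.

If $\mu(B(x,r))<m$, apply \eqref{e:sup} to some $u\in C_c^1(B(x,r))$ with $u(x)=1$ and $|\nabla u|\le2/r$. This gives $r\lec\mu(B(x,r))^{1/d}$, which is \eqref{e:lower}.
\end{proof}

We say an Ahlfors $d$-regular measure $\nu$, with constant $A$ and support $Z$, has the \emph{Morrey property} if there are $q\in(\max\{1,d\},\infty)$ and $C$ such that
\begin{equation}\label{e:morrey}
|u(x)|\le Cr^{1-d/q}\|\nabla u\|_{L^q(\nu)}
\end{equation}
for all $x\in Z$, $0<r<A^{-1}\diam Z$ and $u\in C^1_c(B(x,r))$. Note that $A$ can always be enlarged.

\subsection{Christ--David cubes}

In the rest of this section, $\mu$ is Ahlfors $d$-regular with constant $A$ and support $X\subseteq\R^n$. We use the adjacent systems of cubes constructed by Hyt\"onen and Kairema.

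\begin{theorem}[{\cite[Theorems 2.2 and 4.1]{HK12}}]\label{t:cubes}
There are $\gamma,c_0\in(0,1/2)$ and a bounded number of systems $\cD=\bigcup_{j\in\mathbb Z}\cD_j$ with the following properties, all constants depending only on $n$.
\begin{enumerate}[\rm(1)]
\item In each system, $\cD_j$ is a partition of $X$ into Borel sets that refines $\cD_{j-1}$.
\item Each $Q\in\cD_j$ has a center $x_Q\in X$ and a side length $\ell(Q)$, a fixed multiple of $\gamma^j$, such that
\[
X\cap B(x_Q,c_0\ell(Q))\subseteq Q\subseteq B(x_Q,\ell(Q)).
\]
\item For all $x\in X$ and $t>0$, one of the systems contains a cube $Q$ with $X\cap B(x,t)\subseteq Q$ and $t\le\ell(Q)\lec t$.
\end{enumerate}
\end{theorem}

Cubes of different generations are regarded as distinct, and for cubes $P\subseteq Q$ means that $P$ is $Q$ or one of its descendants. A cube is \emph{small} if $\ell(Q)<A^{-1}\diam X$; then $\mu(Q)\sim\ell(Q)^d$. We need the following variant of \cite[Lemma IV.1.12]{DS93}.

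\begin{lemma}\label{l:packing}
Let $\alpha:\cD\to[0,\infty)$, $\eta\in(0,1)$ and $C>0$. Suppose each small cube $R$ has a family $\cS(R)$ of disjoint subcubes such that
\[
\sum_{P\in\cS(R)}\mu(P)\le(1-\eta)\mu(R)\quad\text{and}\quad\sum_{Q\in\cT(R)}\alpha(Q)\mu(Q)\le C\mu(R),
\]
where $\cT(R)$ consists of the cubes $Q\subseteq R$ contained in no member of $\cS(R)$. Then $\sum_{Q\subseteq R}\alpha(Q)\mu(Q)\le C\eta^{-1}\mu(R)$ for all small $R$.
\end{lemma}

\begin{proof}
Let $\cS^0=\{R\}$ and $\cS^{j+1}=\bigcup_{P\in\cS^j}\cS(P)$. The cubes of $\cS^j$ have total measure at most $(1-\eta)^j\mu(R)$, and lie at least $j$ generations below $R$. So every $Q\subseteq R$ belongs to $\cT(P)$ for some $j$ and some $P\in\cS^j$, and we sum a geometric series.
\end{proof}

\subsection{$\sigma$-numbers}

Let $k$ be the smallest integer with $k\ge d$, so that $1\le k\le n$. For $x\in X$, $t>0$ and $e\in\R^n$, define
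\[
N_{x,t}(e)=\sup\Big\{t^{-d}\Big|\int e\cdot\nabla\psi\,d\mu\Big|:\ \psi\in C^2_c(B(x,t)),\ |D^2\psi|\le t^{-1}\Big\}.
\]
This is a seminorm in $e$, and it measures how far $\mu$ is from being translation invariant in the direction $e$ inside $B(x,t)$. The test functions satisfy $|\nabla\psi|\le1$, so $N_{x,t}(e)\lec|e|$. Similarly, for a cube $Q$, let $N_Q(e)$ be the supremum of $\mu(Q)^{-1}|\int e\cdot\nabla\psi\,d\mu|$ over all $\psi\in C^2_c(\R^n)$ with
\begin{equation}\label{e:test}
X\cap\supp\psi\subseteq Q,\qquad|\nabla\psi|\le1,\qquad|D^2\psi|\le\ell(Q)^{-1}.
\end{equation}
Then $N_Q(e)\le|e|$. We set
\[
\sigma(x,t)=\min_{V\in\cG(n,k)}\ \max_{e\in V,\,|e|=1}N_{x,t}(e),\qquad
\sigma(Q)=\min_{V\in\cG(n,k)}\ \max_{e\in V,\,|e|=1}N_Q(e).
\]
If $Q$ is as in Theorem \ref{t:cubes}(3) and $\psi$ is a test function for $N_{x,t}$, then $t\ell(Q)^{-1}\psi$ satisfies \eqref{e:test}. Hence in that case
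\begin{equation}\label{e:ballcube}
\sigma(x,t)\lec\sigma(Q).
\end{equation}

\section{Proof of the Main Theorem}

We deduce all the results of the introduction from three lemmas. The first is due to David and Semmes; see \cite[Theorem I.2.18 and Proposition II.3.18]{DS93}. A set $\mathscr B\subseteq X\times(0,\diam X)$ is a \emph{Carleson set} if
\[
\int_0^r\mu(\{x\in B(x_0,r):(x,t)\in\mathscr B\})\frac{dt}t\lec r^d
\]
for all $x_0\in X$ and $0<r<\diam X$.

\begin{lemma}[Bilateral approximation by unions of planes]\label{l:baup}
Let $X\subseteq\R^n$ be Ahlfors $d$-regular, where $d<n$ is an integer. Call $(x,t)$ \emph{$\eta$-good} if there is a union $\Sigma$ of $d$-planes such that every point of $X\cap B(x,t)$ is within $\eta t$ of $\Sigma$, and every point of $\Sigma\cap B(x,t)$ is within $\eta t$ of $X$. If for each $\eta>0$ the pairs that are not $\eta$-good form a Carleson set, then $X$ is UR. Its constants depend only on $n$, $d$ and the constants in these hypotheses.
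\end{lemma}

(The case of bounded $X$ reduces to the unbounded one by adding a $d$-plane at distance $\diam X$ from $X$.) The other two lemmas are proved in Sections \ref{s:carleson} and \ref{s:covering}.

\begin{lemma}[Carleson estimate]\label{l:carleson}
There is $K=K(A,d,p)$ such that, if \eqref{e:cap} holds as in Theorem \ref{t:cap}, then for all $x_0\in X$ and $0<r<\diam X$,
\begin{equation}\label{e:carleson}
\int_0^r\int_{B(x_0,r)}\sigma(x,t)^2\,d\mu(x)\frac{dt}t\lec r^d.
\end{equation}
The constant depends only on $n,d,p,A$ and $\ve$.
\end{lemma}

\begin{lemma}[Covering lemma]\label{l:covering}
Under the hypotheses of part {\rm(3)} of the Main Theorem, let $G\subseteq G_{\lambda,\rho}$ be nonempty with $\diam G\le\rho$. Then $G$ lies in the support of an Ahlfors $d$-regular measure with the Morrey property. Its constants depend only on $n,d,p,S$ and $\lambda$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:cap}]
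Let $\eta\in(0,1)$, $x\in X$ and $0<3t<\diam X$, and let $V\in\cG(n,k)$ attain the minimum in $\sigma(x,2t)$.

\smallskip
\noindent{\bf Claim:} there is $c>0$, depending only on $n,d$ and $A$, such that if $\sigma(x,2t)<c\eta^{d+2}$, then
\begin{equation}\label{e:close}
\dist(z,X)<\eta t\quad\text{for all }y\in X\cap B(x,t)\text{ and }z\in(y+V)\cap B(x,t).
\end{equation}

Suppose $y$ and $z$ violate \eqref{e:close}, and write $z=y+he$ with $e\in V$, $|e|=1$ and $0<h<2t$. Take $\varphi\in C^\infty_c(B(0,\eta t))$ with $\varphi\ge0$, $\varphi=1$ on $B(0,\eta t/2)$ and $|D^2\varphi|\lec(\eta t)^{-2}$, and let
\[
\psi(w)=\int_0^h\varphi(w-y-se)\,ds.
\]
Then $\psi\in C^\infty_c(B(x,2t))$, $|D^2\psi|\lec\eta^{-2}t^{-1}$, and
\[
e\cdot\nabla\psi(w)=\varphi(w-y)-\varphi(w-z).
\]
The last term vanishes on $X$, so $\int e\cdot\nabla\psi\,d\mu\ge\mu(B(y,\eta t/2))\gec(\eta t)^d$. Thus $\sigma(x,2t)\ge N_{x,2t}(e)\gec\eta^{d+2}$, and the claim follows.
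\smallskip

Suppose $d<k$. If \eqref{e:close} holds, take $y=x$ and consider a maximal $4\eta t$-separated subset of $(x+V)\cap B(x,t)$. It yields $\gec\eta^{-k}$ disjoint balls of radius $\eta t$, centered on $X$ and contained in $B(x,3t)$. Hence $\eta^{d-k}\lec1$, which fails for small $\eta$. By the claim, $\sigma(x,2t)$ is then bounded below for all $x$ and all small $t$, contradicting \eqref{e:carleson}. So $d=k$.

If $d=n$, then $X$ is trivially UR. If $d<n$, then \eqref{e:close} shows that $(x,t)$ is $\eta$-good: let $\Sigma$ be the union of the planes $y+V$, with $y$ in a finite $\eta t$-net of $X\cap B(x,t)$. By the claim, \eqref{e:carleson} and Chebyshev's inequality, the pairs that are not $\eta$-good form a Carleson set. Now apply Lemma \ref{l:baup}.
\end{proof}

\begin{corollary}\label{c:morrey}
If an Ahlfors $d$-regular measure has the Morrey property, then $d$ is an integer and its support is UR, with constants depending only on $n,d,A,q$ and $C$.
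\end{corollary}

\begin{proof}
By \eqref{e:morrey}, $\capa_q(\overline B(x,\ve r),B(x,r))\ge C^{-q}r^{d-q}$ for every $\ve$. Since $d-k+1>0$, condition \eqref{e:cap} holds with exponent $q$ once $\ve$ is small enough.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) By \eqref{e:lower} and the hypotheses, $\mu$ is Ahlfors $d$-regular. If $A$ is large enough, then balls of radius $r<A^{-1}\diam X$ have measure less than $m$. So \eqref{e:sup} and the growth condition give the Morrey property, and Corollary \ref{c:morrey} applies.

(3) This is Lemma \ref{l:covering} together with Corollary \ref{c:morrey}.

(2) We may assume $d\le n$. Let $E$ be the set of $x\in X$ where the upper density $\limsup_{r\to0}r^{-d}\mu(B(x,r))$ is finite. By the density theorem \cite[Theorem 6.9]{Mat95}, $\cH^d(X\setminus E)=0$. If $d$ is an integer, then $E$ is covered by countably many of the sets $G_{\lambda,\rho}$ in (3), hence by countably many UR sets. These are rectifiable, and so is $X$.

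It remains to show that $\cH^d(X)>0$ forces $d$ to be an integer. By \eqref{e:lower}, the lower density of $\mu$ is bounded below on $X$, so \cite[Theorem 6.9]{Mat95} gives $\mu(E)\gec\cH^d(E)>0$. For $a\in E$, we can choose $r_j\to0$ so that the measures $\mu_j(\,\cdot\,)=r_j^{-d}\mu(a+r_j\,\cdot\,)$ converge weakly to a nonzero tangent measure $\nu$. By \cite[Lemma 14.7]{Mat95}, for $\mu$-almost every $a\in E$ any such $\nu$ satisfies $\nu(B(x,r))\le Cr^d$ for all balls and some $C$. Each $\mu_j$ satisfies \eqref{e:sobolev} with constants $S$ and $mr_j^{-d}$, and $\limsup_j\mu_j(\supp u)\le\nu(\supp u)$ for $u\in C^1_c(\R^n)$. So $\nu$ satisfies \eqref{e:sobolev} with $m=\infty$, and $d$ is an integer by (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:char}]
If $Z$ exists, it is UR by the Main Theorem, and an Ahlfors $d$-regular subset of a UR set is UR \cite{DS91}. Conversely, suppose $X$ is UR, and let $Z$ be the set from \cite[Theorem 1.1]{HVV26}, with $\mu=\cH^d|_Z$. It has a weak $(1,q)$-Poincar\'e inequality for every $q\ge1$. Fix $q>d$. Then \cite[Theorem 5.1]{HK00} gives
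\[
|u(x)-u(y)|\lec|x-y|^{1-d/q}\|\nabla u\|_{L^q(\mu)}\qquad\text{for }x,y\in Z.
\]
If $v=\mu(\supp u)$ is less than a small multiple of $(\diam Z)^d$, then by Ahlfors regularity each $x\in Z$ is within $Cv^{1/d}$ of a point $y\in Z$ with $u(y)=0$. This gives \eqref{e:sup}, and integrating its $q$-th power over $\supp u$ gives \eqref{e:sobolev} with exponent $q$.
\end{proof}

The same argument shows that a weak $(1,p)$-Poincar\'e inequality on an Ahlfors regular set, for any finite $p$, implies the hypotheses of part (1). So Theorem \ref{t:azzam} is a special case of the Main Theorem.

\section{Proof of the Carleson estimate}\label{s:carleson}

In this section $\mu$ is as in Theorem \ref{t:cap}, and \eqref{e:cap} holds with the constant $K$ chosen in \eqref{e:K} below. Implicit constants may depend on $n,d,p,A$ and $\ve$. We fix one of the systems $\cD$ from Theorem \ref{t:cubes}.

\subsection{Reduction to one transversal direction}

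For $W\in\cG(n,k-1)$, $\theta\in(0,1)$ and $Q\in\cD$, define
\[
a_W^\theta(Q)=\min\{N_Q(e):|e|=1,\ \dist(e,W)\ge\theta\}\le1.
\]

\begin{lemma}\label{l:one}
There is $\theta\gec1$ such that, for every $W\in\cG(n,k-1)$ and every small cube $R$,
\[
\sum_{Q\subseteq R}a^\theta_W(Q)^2\mu(Q)\lec\mu(R).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:carleson}, assuming Lemma \ref{l:one}]
Choose $\cW\subseteq\cG(n,k-1)$ with $\#\cW\lec1$ such that each $U\in\cG(n,k-1)$ has $\|\pi_U-\pi_W\|\le\theta/2$ for some $W\in\cW$.

Given $Q$, we select unit vectors $e_1,\dots,e_k$ one at a time. Having chosen $e_1,\dots,e_{j-1}$, take $U\in\cG(n,k-1)$ containing them, take $W\in\cW$ close to $U$ as above, and let $e_j$ attain the minimum in $a_W^\theta(Q)$. Then $e_j$ is at distance at least $\theta/2$ from the span of $e_1,\dots,e_{j-1}$. Consequently the $e_j$ span some $V\in\cG(n,k)$, and each unit vector of $V$ is a combination of them with coefficients $\lec1$. Since $N_Q$ is a seminorm,
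\[
\sigma(Q)\lec\sum_{W\in\cW}a_W^\theta(Q).
\]
By Lemma \ref{l:one}, for every small cube $R$ in any of the systems,
\begin{equation}\label{e:cubecarleson}
\sum_{Q\subseteq R}\sigma(Q)^2\mu(Q)\lec\mu(R).
\end{equation}

Now assign to each pair $(x,t)$ in the integral \eqref{e:carleson} a cube $Q$ as in Theorem \ref{t:cubes}(3). If $Q$ is not small, then $t\gec\diam X$, and these pairs contribute $\lec r^d$ because $\sigma\lec1$. The pairs assigned to a given small cube $Q$ have $d\mu\,dt/t$-measure $\lec\mu(Q)$. The cubes that occur lie in $B(x_0,Cr)$ and have side length $\lec r$. So \eqref{e:carleson} follows from \eqref{e:ballcube} and from \eqref{e:cubecarleson}, applied to the maximal small cubes that occur in each system.
\end{proof}

\subsection{Proof of Lemma \ref{l:one}: Part I}

We first find a divergence-free field with a transversal average. Let $p'$ be the exponent conjugate to $p$, and let $s=\min\{p',2\}$. Since $p$ is finite, $s>1$.

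\begin{lemma}\label{l:field}
There is $\Lambda\lec1$, with $\Lambda\ge1$, such that the following holds. For each $W\in\cG(n,k-1)$ and each small cube $R$, there are a cube $Q_0\subseteq R$ with $\ell(Q_0)\gec\ell(R)$, a unit vector $\omega\in W^\perp$, and a vector field $F:Q_0\to\R^n$ such that
\begin{equation}\label{e:size}
\omega\cdot F_{Q_0}=1,\qquad\int_{Q_0}|F|^s\,d\mu\le\Lambda^s\mu(Q_0),
\end{equation}
and
\begin{equation}\label{e:divfree}
\int_{Q_0}F\cdot\nabla\psi\,d\mu=0\quad\text{for all }\psi\in C^1_c(\R^n)\text{ with }X\cap\supp\psi\subseteq Q_0.
\end{equation}
\end{lemma}

\begin{proof}
After translating and rescaling, we may assume $x_R=0$ and $c_0\ell(R)=1$. Let $\Omega=B(0,1)$ and $E=\overline B(0,\ve)$. Then $X\cap\Omega\subseteq R$, and
\[
\kappa:=\capa_p(E,\Omega)\ge K\ve^{d-k+1}.
\]

Call $u\in C^1_c(\Omega)$ admissible if $u\ge1$ on $E$. The gradients of admissible functions form a convex subset of $L^p(\mu|_\Omega;\R^n)$ at distance $\kappa^{1/p}$ from the origin. By the Hahn--Banach theorem, there is $F\in L^{p'}(\mu|_\Omega;\R^n)$ with
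\begin{equation}\label{e:dual}
\|F\|_{p'}\le\kappa^{-1/p}\quad\text{and}\quad\int F\cdot\nabla u\,d\mu\ge1\text{ for all admissible }u.
\end{equation}
Adding any multiple of $\psi\in C^1_c(\Omega\setminus E)$ to an admissible function keeps it admissible, so $\int F\cdot\nabla\psi\,d\mu=0$ for such $\psi$. This remains true if $\psi\in C^1_c(\R^n)$ only satisfies $X\cap\supp\psi\subseteq\Omega\setminus E$. To see this, multiply $\psi$ by a cutoff in $C_c^\infty(\Omega\setminus E)$ that equals $1$ near $X\cap\supp\psi$; this does not change $\nabla\psi$ on $X$.

Next we test \eqref{e:dual} with a function adapted to the slab
\[
T=\{y:|\pi_Wy|\le1/2,\ |\pi_{W^\perp}y|\le4\ve\}\subseteq B(0,3/5).
\]
The set $T\cap X$ can be covered by $C(d)\ve^{1-k}$ balls of radius $10\ve$ centered on $X$, so $\mu(T)\le C_1A\ve^{d-k+1}$ with $C_1=C_1(d)$. We choose
\begin{equation}\label{e:K}
K=16^pC_1A,
\end{equation}
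so that $\kappa\ge16^p\mu(T)$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\le2$, and set
\[
\Phi(y)=\chi(4|\pi_Wy|)\,\chi\Big(\frac{|\pi_{W^\perp}y|}{2\ve}\Big).
\]
Then $\Phi$ is admissible and supported in $T$, and $|\pi_W\nabla\Phi|\le8$. Therefore
\[
\Big|\int F\cdot\pi_W\nabla\Phi\,d\mu\Big|\le8\kappa^{-1/p}\mu(T)^{1/p}\le\frac12.
\]
Writing $g=\pi_{W^\perp}\nabla\Phi$, we conclude from \eqref{e:dual} that
\begin{equation}\label{e:transversal}
\int F\cdot g\,d\mu\ge\frac12.
\end{equation}

The field $g$ takes values in $W^\perp$ and is supported in $\{2\ve\le|y|\le3/5\}$. Its supremum and its Lipschitz constant are $\lec1$, and so is $\|F\|_{L^s(\mu|_\Omega)}$. Consider the cubes $Q$ of one generation, of side length $\ell<\ve/4$, that meet $\supp g$. They all lie in $\Omega\setminus E$. By \eqref{e:transversal},
\[
\sum_Qg(x_Q)\cdot F_Q\,\mu(Q)\ge\frac12-C\ell\ge\frac14,
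\]
provided we fix $\ell\sim1$ small enough. Since $\sum_Q\mu(Q)\lec1$, one of these cubes, $Q_0$, has $|\pi_{W^\perp}F_{Q_0}|\gec1$. Let $\omega$ be the unit vector in the direction of $\pi_{W^\perp}F_{Q_0}$, and divide $F$ by $\omega\cdot F_{Q_0}$. As $\mu(Q_0)\sim1$, this gives \eqref{e:size}, and \eqref{e:divfree} holds because $Q_0\subseteq\Omega\setminus E$.
\end{proof}

\subsection{Proof of Lemma \ref{l:one}: Part II}

Fix $W$ and a small cube $R$, and let $Q_0$, $\omega$, $F$ and $\Lambda$ be given by Lemma \ref{l:field}. With $s'$ conjugate to $s$, put
\[
\eta=\tfrac12(2\Lambda)^{-s'},\qquad M=\Lambda/\eta,\qquad\theta=\frac1{2M}.
\]
None of these depends on $W$ or $R$. Let $\cS$ be the family of maximal cubes $P\subseteq Q_0$ for which
\[
\omega\cdot F_P<\tfrac12\qquad\text{or}\qquad|F|_P>M,
\]
and let $\cT$ be the family of cubes $Q\subseteq Q_0$ contained in no member of $\cS$. By \eqref{e:size}, $Q_0\in\cT$.

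\smallskip
\noindent{\bf Claim 1:} $\sum_{P\in\cS}\mu(P)\le(1-\eta)\mu(Q_0)$.
\smallskip

Let $U_1$ be the union of the cubes $P\in\cS$ with $\omega\cdot F_P<1/2$, and let $U_2$ be the union of the remaining cubes of $\cS$. Then
\[
\mu(U_2)\le M^{-1}\int_{Q_0}|F|\,d\mu\le\eta\mu(Q_0).
\]
By \eqref{e:size} and H\"older's inequality,
\[
\mu(Q_0)=\int_{Q_0}\omega\cdot F\,d\mu\le\frac12\mu(Q_0)+\Lambda\mu(Q_0)^{1/s}\mu(Q_0\setminus U_1)^{1/s'}.
\]
So $\mu(Q_0\setminus U_1)\ge2\eta\mu(Q_0)$, and Claim 1 follows.

\smallskip
\noindent{\bf Claim 2:} $\sum_{Q\in\cT}a^\theta_W(Q)^2\mu(Q)\lec\mu(Q_0)$.
\smallskip

If $Q\in\cT$, then $\omega\cdot F_Q\ge1/2$ and $|F_Q|\le M$. As $\omega\in W^\perp$, the unit vector $F_Q/|F_Q|$ is at distance at least $\theta$ from $W$, and so
\begin{equation}\label{e:aN}
a^\theta_W(Q)\le2N_Q(F_Q).
\end{equation}
To estimate the right side, we expand $F$ in martingale differences. Define
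\[
\Delta_P=\begin{cases}\sum_{P'\text{ child of }P}(F_{P'}-F_P)\mathbf 1_{P'}&\text{if }P\in\cT,\\[2pt](F-F_P)\mathbf 1_P&\text{if }P\in\cS,\end{cases}
\]
and let $b_P$ be the mean of $|\Delta_P|$ over $P$. Each $\Delta_P$ has integral zero. By martingale convergence, for $Q\in\cT$ we have
\begin{equation}\label{e:expand}
(F-F_Q)\mathbf 1_Q=\sum_{P\in\cT\cup\cS,\ P\subseteq Q}\Delta_P\qquad\text{in }L^1(\mu).
\end{equation}

The parent of a cube in $\cS$ belongs to $\cT$ and has comparable measure. Hence $|F|_P\lec M$ for all $P\in\cT\cup\cS$, and in particular $b_P\lec M$ for $P\in\cS$. The functions $\Delta_P$ with $P\in\cT$ are orthogonal in $L^2(\mu)$. Their sum over all generations above a given one telescopes, and so it is $\lec M$ pointwise. Together these facts give
\begin{equation}\label{e:bessel}
\sum_{P\in\cT\cup\cS}b_P^2\,\mu(P)\lec M^2\mu(Q_0)\lec\mu(Q_0).
\end{equation}

Now let $Q\in\cT$ and let $\psi$ satisfy \eqref{e:test}. Then $\nabla\psi=0$ on $X\setminus Q$, and $|\nabla\psi-\nabla\psi(x_P)|\le\ell(P)/\ell(Q)$ on each cube $P$. Using \eqref{e:divfree} and then \eqref{e:expand}, with $P$ ranging over $\cT\cup\cS$, we find
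\begin{align*}
\Big|\int F_Q\cdot\nabla\psi\,d\mu\Big|
&=\Big|\int_Q(F-F_Q)\cdot\nabla\psi\,d\mu\Big|\\
&\le\sum_{P\subseteq Q}\Big|\int_P\Delta_P\cdot(\nabla\psi-\nabla\psi(x_P))\,d\mu\Big|
\le\sum_{P\subseteq Q}\frac{\ell(P)}{\ell(Q)}b_P\,\mu(P).
\end{align*}
Since $\sum_{P\subseteq Q}\frac{\ell(P)}{\ell(Q)}\mu(P)\le2\mu(Q)$, the Cauchy--Schwarz inequality yields
\[
N_Q(F_Q)^2\mu(Q)\le2\sum_{P\subseteq Q}\frac{\ell(P)}{\ell(Q)}b_P^2\,\mu(P).
\]
We sum this over $Q\in\cT$ and exchange the order of summation. For fixed $P$ we have $\sum_{Q\supseteq P}\ell(P)/\ell(Q)\le2$, so Claim 2 follows from \eqref{e:aN} and \eqref{e:bessel}.
\smallskip

Finally, let $\cS(R)$ consist of $\cS$ together with all subcubes of $R$, other than $Q_0$, in the generation of $Q_0$. By Claim 1, these cubes have total measure at most $\mu(R)-\eta\mu(Q_0)$, and $\mu(Q_0)\gec\mu(R)$. The family $\cT(R)$ of Lemma \ref{l:packing} consists of $\cT$ and of the cubes in the boundedly many generations between $R$ and $Q_0$. Since $a_W^\theta\le1$, Claim 2 shows that Lemma \ref{l:packing} applies with $\alpha=(a_W^\theta)^2$. This proves Lemma \ref{l:one}. \qed

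\section{Proof of the covering lemma}\label{s:covering}

In this section $\mu$ satisfies \eqref{e:sobolev}, $d\le n$ is an integer, $q=p+d$, and implicit constants may depend on $n,d,p,S$ and $\lambda$. The set $G_{\lambda,\rho}$ is closed, so we may assume $G$ is compact. Write $\delta(y)=\dist(y,G)$. By the definition of $G_{\lambda,\rho}$,
\begin{equation}\label{e:near}
\mu(B(y,r))\le\lambda(\delta(y)+r)^d<m\qquad\text{whenever }\delta(y)+r\le1000\rho.
\end{equation}
Also, \eqref{e:lower} and the bound $m>\lambda\rho^d$ give
\begin{equation}\label{e:lower2}
\mu(B(y,r))\gec r^d\qquad\text{for }y\in X,\ 0<r\le\rho.
\end{equation}

\subsection{A network of discs}

Let $Y=\{y\in X:0<\delta(y)\le\rho\}$. By the $5r$-covering lemma, there are points $z_i\in Y$ such that, with $r_i=\delta(z_i)/100$, the balls $B(z_i,r_i)$ cover $Y$ and the balls $B(z_i,r_i/5)$ are disjoint. Write $i\approx j$ if $B(z_i,2r_i)$ meets $B(z_j,2r_j)$; this includes $i=j$. In that case $r_j/r_i\in[49/51,51/49]$ and $|z_i-z_j|<5r_i$. In particular, each $i$ is related to boundedly many $j$.

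For $i\approx j$, let $D_{ij}$ be a closed flat $d$-dimensional disc, with center $z_i$ and radius $5r_i$, that contains $z_j$. On $D_{ij}$ we have $95r_i\le\delta\le105r_i$. Define
\[
Z=G\cup\bigcup_{i\approx j}D_{ij},\qquad\nu=\mu|_G+\sum_{i\approx j}\cH^d|_{D_{ij}}.
\]
The discs can accumulate only on $G$, so $Z$ is compact, and $\diam Z\le4\rho$.

\begin{lemma}\label{l:upper}
For $x\in\R^n$ and $0<r\le4\rho$, we have $\nu(B(x,r))\lec r^d$.
\end{lemma}

\begin{proof}
First, $\mu(G\cap B(x,r))\le\lambda(2r)^d$. Next, suppose $D_{ij}$ meets $B(x,r)$ and $r_i\ge r$. Then $94r_i\le\delta(x)\le106r_i$ and $|x-z_i|\le6r_i$. By the disjointness of the balls $B(z_i,r_i/5)$, there are boundedly many such discs, and each contributes $\lec r^d$.

If instead $D_{ij}$ meets $B(x,r)$ and $r_i<r$, then $\delta(x)\le106r$ and $B(z_i,r_i/5)\subseteq B(x,7r)$. By \eqref{e:lower2} and \eqref{e:near}, the total contribution of these discs is
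\[
\lec\sum_ir_i^d\lec\sum_i\mu(B(z_i,r_i/5))\le\mu(B(x,7r))\le\lambda(113r)^d.\qedhere
\]
\end{proof}

\subsection{Transferring the inequality}

\begin{lemma}\label{l:transfer}
If $x\in Z$, $0<r<\rho/1000$ and $u\in C^1_c(B(x,r))$, then
\[
|u(x)|\lec r^{1-d/q}\|\nabla u\|_{L^q(\nu)}.
\]
\end{lemma}

This finishes the proof of Lemma \ref{l:covering}. Indeed, applied to a bump function, it gives $\nu(B(x,r))\gec r^d$ for the same $x$ and $r$. With Lemma \ref{l:upper}, this shows that $\nu$ is Ahlfors $d$-regular with support $Z\supseteq G$. Taking its regularity constant $A$ to be at least $4000$, Lemma \ref{l:transfer} is the Morrey property.

\begin{proof}[Proof of Lemma \ref{l:transfer}]
We will use the classical Morrey inequality: since $q>d$, on a flat $d$-disc $D$ of radius $t$ we have
\begin{equation}\label{e:disc}
\operatorname*{osc}_Du\lec t^{1-d/q}\|\nabla u\|_{L^q(\cH^d|_D)}.
\end{equation}

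\noindent{\bf Case 1:} $\delta(x)\ge100r$. Then $x$ lies in some $D_{ij}$, and $r\le5r_i$. Shrinking $D_{ij}$ toward $x$, we get a disc $D\subseteq D_{ij}$ of radius $r$ that contains $x$. It also contains a point outside $B(x,r)$, where $u$ vanishes, so \eqref{e:disc} gives the result.

\smallskip
\noindent{\bf Case 2:} $\delta(x)<100r$. We build a function to which Lemma \ref{l:sup} can be applied. Choose a Whitney partition of unity $\varphi_i\in C^\infty_c(B(z_i,2r_i))$, with $\varphi_i\ge0$, $|\nabla\varphi_i|\lec r_i^{-1}$ and $\sum_i\varphi_i=1$ on $\bigcup_iB(z_i,r_i)$. On $\R^n\setminus G$, define the smooth function
\[
v=\sum_iu(z_i)\varphi_i.
\]
If $u(z_i)\neq0$, then $z_i\in B(x,r)$ and $r_i<1.01r$, so $\supp\varphi_i\subseteq B(x,4r)$. On $B(x,4r)$ we have $\delta<104r<\rho$, and hence $X\cap B(x,4r)\subseteq G\cup Y$.

Let $o_i=\max_{j\approx i}|u(z_j)-u(z_i)|$. On $B(z_i,r_i)$ we can write $v-u(z_i)=\sum_{j\approx i}(u(z_j)-u(z_i))\varphi_j$, so
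\begin{equation}\label{e:v}
|v-u(z_i)|\le o_i\quad\text{and}\quad|\nabla v|\lec o_i/r_i\qquad\text{on }B(z_i,r_i).
\end{equation}
By \eqref{e:near}, $\mu(B(z_i,r_i))\lec r_i^d$. With \eqref{e:disc}, this gives
\begin{equation}\label{e:energy}
\int_Y|\nabla v|^q\,d\mu\lec\sum_ir_i^{d-q}o_i^q\lec\sum_{i\approx j}\int_{D_{ij}}|\nabla u|^q\,d\cH^d\le\int|\nabla u|^q\,d\nu.
\end{equation}

For $0<\tau<\rho/2$, let $\zeta_\tau$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $\{\delta\le\tau\}$ and to $0$ on $\{\delta\ge2\tau\}$, with $|\nabla\zeta_\tau|\lec\tau^{-1}$. Set
\[
u_\tau=\zeta_\tau u+(1-\zeta_\tau)v\in C^1_c(B(x,4r)).
\]
We claim that
\begin{equation}\label{e:layer}
|\nabla u_\tau(y)|\lec\sup_{B(y,\tau)}|\nabla u|\qquad\text{for }y\in X\text{ with }\delta(y)\le2\tau.
\end{equation}
This is clear if $\delta(y)<\tau$. Otherwise $y\in B(z_i,r_i)$ for some $i$ with $r_i\le2\tau/99$, and all the points $z_j$ with $j\approx i$ lie in $B(y,\tau)$. By \eqref{e:v} and the mean value theorem, both $|\nabla v(y)|$ and $\tau^{-1}|u(y)-v(y)|$ are bounded by a multiple of the right side of \eqref{e:layer}, and the claim follows.

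The sets $\{\delta\le2\tau\}$ decrease to $G$ as $\tau\to0$, and $\nabla u$ is continuous. So \eqref{e:energy}, \eqref{e:layer} and dominated convergence give
\[
\limsup_{\tau\to0}\int|\nabla u_\tau|^q\,d\mu\lec\int_G|\nabla u|^q\,d\mu+\int_Y|\nabla v|^q\,d\mu\lec\int|\nabla u|^q\,d\nu.
\]
By \eqref{e:near}, $\mu(\supp u_\tau)\le\lambda(104r)^d<m$. Hence Lemma \ref{l:sup} applies, and
\begin{equation}\label{e:final}
\limsup_{\tau\to0}\,\sup_X|u_\tau|\lec r^{1-d/q}\|\nabla u\|_{L^q(\nu)}.
\end{equation}

If $x\in G$, then $u(x)=u_\tau(x)$ and we are done. Otherwise $x\in D_{ij}$ for some $i\approx j$, and $r_i\le\delta(x)/95\lec r$. For small $\tau$ we have $u_\tau(z_i)=v(z_i)$, so \eqref{e:final} bounds $|v(z_i)|$. By \eqref{e:v} and \eqref{e:disc},
\[
|u(x)-v(z_i)|\le|u(x)-u(z_i)|+o_i\lec r^{1-d/q}\|\nabla u\|_{L^q(\nu)},
\]
which completes the proof.
\end{proof}

\end{document}
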